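# Favourite points of random walks and Lévy processes: the exact escape rate and the total number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an integral test for the rate of escape of the most visited points of one-dimensional random walks and Lévy processes. No symmetry is assumed. The test covers all strictly stable processes of index $\alpha\in(1,2]$, and it is new even for Brownian motion. We also show that the number of distinct favourite sites of a random walk up to time $t$ has order $(\log t)^3$, which answers a question of Erdős and Révész. Finally, we identify the critical gauge for the sets that favourite points can hit.

## 1. Introduction

Let $X$ start at $0$ and be one of the following:

- a real Lévy process, with $\mathbb Ee^{i\xi X_t}=e^{-t\psi(\xi)}$;
- an irreducible random walk on $\mathbb Z$, with $\psi(\xi)=1-\mathbb Ee^{i\xi X_1}$ and $X_t=X_{\lfloor t\rfloor}$.

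Let $L_t(x)$ be the density of the occupation measure with respect to Lebesgue or counting measure. Write $z^*=\sup_xz(x)$ for a function $z$. The set of *favourite points* at time $t>0$ is
$$\mathcal V_t=\{x:L_t(x)=L_t^*\},$$
and $V_t$ denotes any element of it. For a walk $\mathcal V_t\subset\mathcal V_{\lceil t\rceil}$, and our results also hold with times restricted to integers.

### Previous results

*Escape rate.* For Brownian motion and simple random walk, Bass and Griffin [4] proved that $\liminf_{t\to\infty}|V_t|(\log t)^\gamma/\sqrt t$ is $0$ for $\gamma<1$ and $\infty$ for $\gamma>11$. They asked for the exact rate. The best known result is that the liminf is $0$ for $\gamma\le1$ (Lifshits and Shi [11]) and $\infty$ for $\gamma>1$ (Bass [2]).

Transience, with non-sharp rates, was proved for symmetric stable processes by Bass, Eisenbaum and Shi [3]; see also [13, Ch. 11]. Marcus [12] and Li, Xiao and Yang [10] extended this to further symmetric Lévy processes. These proofs use a Gaussian isomorphism theorem, which requires symmetry. To my knowledge, the correct power of the logarithm was not known for any stable process of index $\alpha<2$.

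*Total number.* For a walk let $\mathcal N(t)=\#\bigcup_{0<u\le t}\mathcal V_u$. Erdős and Révész [7] asked whether, for simple random walk, $\mathcal N(t)\le(\log t)^c$ eventually for some $c$. The survey [15, §3.6] lists this as open and records Adelman's lower bound $c\log t$. I know of no later progress.

*Polar sets.* A set $K$ is *polar* if almost surely $\mathcal V_t\cap K=\emptyset$ for all $t>0$. Eisenbaum and Khoshnevisan [6] proved that points are polar for a class of symmetric processes. The paper [10] enlarges this class and records the case of general compact sets as open.

### Results

Put $\Psi=\operatorname{Re}\psi$. Consider the condition that, for some $\alpha>1$ and $c,C>0$,
$$\Psi(\lambda\xi)\ge c\lambda^\alpha\Psi(\xi)>0,\qquad|\operatorname{Im}\psi(\xi)|\le C\Psi(\xi).\tag{1.1}$$

- $(H_\infty)$: (1.1) holds for $0<\xi\le\lambda\xi\le1$. In the Lévy case we also require jointly continuous local times.
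- $(H_0)$: $X$ is a Lévy process and (1.1) holds for $1\le\xi\le\lambda\xi$.

Strictly stable processes of index in $(1,2]$ satisfy both conditions. Condition $(H_\infty)$ holds for every irreducible mean-zero walk that has finite variance or is attracted to a stable law of index greater than $1$. Conditions (C1) and (C2) of [10] imply (1.1) in the respective ranges. We impose no upper index, so the boundary case of upper index $2$, left open in [10], is allowed.

The spatial scale at time $t$ is $a(t)=\sup\{r:t\Psi(1/r)\ge1\}$.

**Theorem 1.** *Assume $(H_\infty)$. There is $C$ such that for $t\ge C$, $C\le r\le a(t)/C$ and $\delta=r/a(t)$,*
$$\begin{aligned}C^{-1}\delta\log^2(1/\delta)&\le\mathbb P\big(\mathcal V_u\subset[-r,r]\text{ for some }u\ge t\big)\\&\le\mathbb P\big(\mathcal V_u\cap[-r,r]\ne\emptyset\text{ for some }u\ge t\big)\le C\delta\log^2(1/\delta).\end{aligned}$$
*If $(H_0)$ also holds, this is true for all $t>0$ and $0<r\le a(t)/C$.*

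**Theorem 2 (integral test).** *Let $f>0$ be nonincreasing. Under $(H_\infty)$, almost surely, for every choice of $V_t$,*
$$\liminf_{t\to\infty}\frac{|V_t|}{a(t)f(t)}=\begin{cases}0&\text{if }\int^\infty f(t)(\log\log t)^2\,\frac{dt}t=\infty,\\ \infty&\text{otherwise.}\end{cases}$$
*Under $(H_0)$, the same dichotomy holds for $\liminf_{t\to0}|V_t|/(a(t)f(1/t))$.*

For example, every strictly $\alpha$-stable process with $1<\alpha\le2$, and simple random walk with $\alpha=2$, satisfies
$$\liminf_{t\to\infty}\frac{|V_t|\,\log t\,(\log\log t)^\gamma}{t^{1/\alpha}}=\begin{cases}0,&\gamma\le3,\\\infty,&\gamma>3.\end{cases}$$

**Theorem 3 (the Erdős–Révész problem).** *For a walk satisfying $(H_\infty)$ and $t\ge2$,*
$$\mathbb E\,\mathcal N(t)\le C(\log t)^3,\qquad\mathbb E\,[1/\mathcal N(t)]\le C(\log t)^{-3}.$$
*Hence $\mathcal N(t)$ has order $(\log t)^3$ in mean and in probability. For every $\varepsilon>0$, almost surely for all large $t$,*
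$$(\log\log t)^{-1-\varepsilon}\le\mathcal N(t)/(\log t)^3\le(\log\log t)^{1+\varepsilon}.$$

Let $\mathcal H_\beta$ be the Hausdorff measure with gauge $r\log^\beta(1/r)$.

**Theorem 4 (polar sets).**

*(a) Under $(H_0)$, every set $K$ with $\mathcal H_2(K)=0$ is polar. In particular, every set of Hausdorff dimension less than $1$ is polar.*

*(b) Let $X$ be strictly stable of index in $(1,2]$. A compact set $K$ is not polar if it carries a probability measure $\mu$ with*
$$\iint\frac{\mu(dx)\,\mu(dy)}{|x-y|\log^3(2+1/|x-y|)}<\infty.\tag{1.2}$$

By Frostman's lemma, (b) applies whenever $\mathcal H_\beta(K)>0$ for some $\beta<2$. So the exponent $2$ in (a) is sharp. We do not decide whether (1.2) is necessary.

### Method

There are $n\approx\log(1/\delta)$ dyadic scales between $\delta$ and $1$. At a typical time, the favourite point lies in $[-\delta,\delta]$ with probability of order $\delta$ (§3). The closest competitor among the $n$ scales trails by about $1/n$ standard deviations. It therefore takes local time of order $n^{-2}$ to dislodge the favourite. Sections 4 and 5 prove the two halves of this last statement.

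Using translation invariance and a change of measure to study the location of a maximum goes back to Molchan [14]; see also [2, 10]. We replace the Gaussian tools by the rerooting of loops (compare [9]) and the deletion of excursions. The decomposition in §5 is similar in spirit to one used for planar walks in [8].

## 2. Preliminaries

### 2.1 Reduction and scaling

Suppose $(H_0)$ holds. Remove the jumps of size greater than $R$, and add an independent compound Poisson process with bounded jumps that makes the mean zero. This changes $\psi$ by a bounded function. The new process satisfies (1.1) at all frequencies, and it has jointly continuous local times by [1].

The two processes agree up to a positive time. Moreover, on a fixed time interval, $X$ has no large jump with probability tending to $1$ as $R\to\infty$, and the added process has no jump with positive probability. So it suffices to prove the statements made under $(H_0)$ when both hypotheses hold.

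From now on $(H_\infty)$ holds. Put $r_*=0$ if $(H_0)$ also holds, and $r_*=1$ otherwise. All radii are positive and at least $r_*$. Define
$$v(r)=\frac1{r\Psi(1/r)}.$$
By (1.1) and the subadditivity of $\sqrt\Psi$,
$$c(R/r)^{\alpha-1}\le v(R)/v(r)\le CR/r\qquad(r_*\le r\le R).\tag{2.1}$$

To *rescale by $\rho\ge r_*$* means to divide space by $\rho$, local time by $v(\rho)$, and time by $\rho v(\rho)$. Then $r_*$ becomes $r_*/\rho$ and $v$ becomes $v(\rho\,\cdot)/v(\rho)$. We call the result *normalized*; it has $v(1)=1$. Constants $c,C$ may depend on the original process and on parameters declared fixed, but never on $\rho$.

For walks, intervals are intersected with the lattice, and $dx$ is the rescaled counting measure. Let $\kappa$ be the local time contributed by one step, with $\kappa=0$ in the Lévy case. Thus $\kappa\le Cv(r)$ for $r\ge r_*$.

### 2.2 Excursions

By the Chung–Fuchs criterion $X$ is recurrent. Since it has local times, all hitting times $T_x$ are finite.

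The excursions from $0$ form a Poisson process with intensity $d\ell\otimes\nu$. We call $\ell$ the *clock*. For a Lévy process the clock is the local time at $0$. For a walk we attach the successive excursions to the points of an independent Poisson process of rate $1/\kappa$. We give excursions independent uniform marks, so that $\nu$ has no atoms.

Write $e(x)$ for the local time at $x$ of an excursion $e$, and $\zeta$ for its duration. Let $\tau_\ell$ be the time at which the excursions with clock at most $\ell$ are completed, with $\tau_0=T_0$ under $\mathbb P_z$. Put
$$Z_\ell=L_{\tau_\ell},\qquad\Omega(\lambda,r)=\sup_{\ell\ge0,\ |x|\le r}|Z_\ell(x)\wedge\lambda-\ell\wedge\lambda|.$$
The process $Z$ has stationary independent increments, and $\int Z_\ell\,dx=\tau_\ell$.

Say that $t$ has *clock value* $\ell$ if $\tau_{\ell-}\le t\le\tau_\ell$, where $\tau_{0-}=0$. In that case $|L_t(x)\wedge\lambda-\ell\wedge\lambda|\le\Omega(\lambda,r)$ for $|x|\le r$.

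For $f\ge0$, the exponential martingale and the inequality $e^{-x}-1+x\le x^2/2$ give
$$\mathbb P\Big(\sup_{\ell\le\lambda}\Big[\ell\nu(f)-\sum_{\text{clock}\le\ell}f(e)\Big]\ge u\Big)\le\exp\Big(-\frac{u^2}{2\lambda\nu(f^2)}\Big).\tag{2.2}$$

We use two published facts. First,
$$h(x):=\mathbb EL_{T_x}(0)=\frac1\pi\int(1-\cos x\xi)\operatorname{Re}\frac1{\psi(\xi)}\,d\xi,$$
where the integral is over $\mathbb R$ or $[-\pi,\pi]$; see [5, Ch. V] and [16, Ch. VII]. Second, joint continuity of local times implies that Dudley's entropy integral of $[0,1]$ for the metric $\sqrt{h(x-y)}$ is finite [1].

**Lemma 2.1.** *The following hold uniformly under rescaling.*

*(a) $h(x)\le Cv(r)$ for $|x|\le r$, and $h(x)\ge cv(|x|)$ for $|x|\ge r_*$, $x\neq0$.*

*(b) For $x,y\ne0$ we have $\nu(e(x))=1$, $\nu(T_x<\zeta)=1/h(x)$, and*
$$\nu(e(x)e(y))\le2(h(x)\wedge h(y)),\qquad\mathbb P_y(T_x<T_0)\le h(y)/h(x).$$

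*(c) We have $\mathbb EL_{rv(r)}(0)\ge cv(r)$ and $\nu(e\text{ leaves }[-r,r])\asymp1/v(r)$. Also*
$$\nu(\zeta>rv(r))\le C/v(r),\qquad\mathbb P(\tau_\ell>rv(r))\le C\ell/v(r).$$

*(d) For all $z$ and all $\lambda,u>0$, $\ \mathbb P_z\big(\Omega(\lambda,r)\ge u\sqrt{\lambda v(r)}\big)\le Ce^{-cu^2}$.*

*Proof.* (a) Split the integral for $h$ at $|\xi|=1/r$ and use (1.1) and (2.1). If $r_*=1$, the frequencies $|\xi|\ge1$ contribute a bounded amount, because local times exist. For the lower bound keep only $1/2\le|x\xi|\le1$.

(b) The identity $\nu(e(x))=1$ expresses the invariance of $dx$ for the recurrent process. Put $g(x,y)=\mathbb E_xL_{T_0}(y)=\mathbb P_x(T_y<T_0)h(y)$. The Markov property gives $\nu(T_x<\zeta)g(x,y)\le\nu(e(y))=1$, with equality for $y=x$. Hence $g(x,y)\le h(x)\wedge h(y)$. It also gives $\nu(e(x)e(y))\le g(x,y)+g(y,x)$.

(c) Let $S$ be the exit time from $[-r,r]$. Dynkin's formula gives $\mathbb E(1-\cos\xi X_{S\wedge t})\le t|\psi(\xi)|$. Averaging over $|\xi|\le1/r$ yields $\mathbb P(S\le t)\le Ct/(rv(r))$. So the expected time spent in $[-r,r]$ before time $rv(r)$ is at least $crv(r)$. Since $\mathbb EL_t(x)\le\mathbb EL_t(0)$, the first claim follows.

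For $q=1/(rv(r))$ we deduce
$$\nu(1-e^{-q\zeta})\le\Big(\mathbb E\int_0^\infty e^{-qt}\,dL_t(0)\Big)^{-1}\le C/v(r).$$
This gives the two displayed bounds. Together with the bound on $S$, it also gives $\mathbb P(\tau_\ell<S)\ge1/2$ for $\ell=cv(r)$. Hence the rate of leaving $[-r,r]$ is at most $C/v(r)$. The reverse bound follows from (a) and (b).

(d) This is Barlow's chaining argument. Use the excursions from $x$, and let $Z^x$ be the analogue of $Z$. Then
$$\sup_t\,[L_t(x)\wedge\lambda-L_t(y)\wedge\lambda]\le\sup_{\ell\le\lambda}[Z^x_\ell(x)\wedge\lambda-\ell]+\sup_{\ell\le\lambda}[\ell-Z_\ell^x(y)]^+.$$
By (2.2) and (b), the last term is sub-Gaussian with variance parameter $C\lambda h(x-y)$. The first term on the right vanishes in the Lévy case. For walks it is a Poisson deviation bounded by $\lambda$, so it is sub-Gaussian with parameter $C\lambda\kappa\le C\lambda h(x-y)$ for $x\ne y$. The same Poisson bound handles $\sup_\ell|Z_\ell(0)\wedge\lambda-\ell\wedge\lambda|$.

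Now apply Dudley's chaining bound to $x\mapsto(L_t(x)\wedge\lambda)_{t\ge0}$, with the supremum norm. By (a) and (2.1), the entropy integral of $[-r,r]$ is at most $C\sqrt{v(r)}$. If $r_*=1$, the scales below $1$ contribute only $C\sqrt{\log 2r}\le C\sqrt{v(r)}$. ∎

For normalized $X$ and fixed $b$ we record two consequences:
$$\mathbb P(L_T^*\le b)\le Ce^{-cT},\tag{2.3}$$
$$\mathbb P\Big(\sup_t\ \sup_{x,y\in[-b,b],\,|x-y|\le r}|L_t(x)\wedge b-L_t(y)\wedge b|>\tfrac18\Big)\le Cr^3\qquad(r_*\le r\le1).\tag{2.4}$$
For (2.3), use (c) to choose a time $t_0$ with $\mathbb P(L^*_{t_0}>b)\ge1/2$, and use independent increments. For (2.4), apply (d) on $C/r$ intervals.

**Conventions for §§3–5.** The process is normalized and $b\ge4$ is fixed. The integer $n$ is large, and
$$\delta=2^{-n}\ge r_*,\quad I=[-\delta,\delta],\quad r_k=2^{-k},\quad v_k=v(r_k),\quad\sigma_k=\sqrt{v_k}.$$
By (2.1), $v_k$ decays geometrically up to constants. In particular $\sum_{i\le k}1/v_i\le C/v_k$. *Negligible* means $O(\delta^3)$.

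## 3. The favourite point at one time

Let $V(z)$ be the leftmost maximizer of a profile $z$.

**Lemma 3.1.** *(a) For $T\ge0$,*
$$\int_{1/2}^b\mathbb P(|V(Z_\ell)|\le\delta,\ \tau_\ell\ge T)\,d\ell\le C\delta e^{-cT}+C\delta^3.$$
*(b) If $b$ is large enough, the same integral with $T=1/b$ is at least $c\delta$.*

*Proof.* Define measures on profiles by $Q_{xy}=\int_0^\infty\mathbb P_x(Z^y_\ell\in\cdot)\,d\ell$, and put $Q=Q_{00}$. Cut a path from $0$ to $0$ at a visit to $x\neq0$. The Markov property gives $z(x)Q(dz)=Q_{0x}*Q_{x0}$, where convolution refers to addition of profiles. Convolution is commutative, so
$$z(x)\,Q_{00}(dz)=z(0)\,Q_{xx}(dz).$$

Put $m_r(z)=\int_{|y-V(z)|\le r}z(y)\,dy$. Let $G\ge0$ be a translation-invariant functional that vanishes at the zero profile. Multiply the last identity by $(G/m_R)1\{|V|\le\delta,\ |V-x|\le R\}$. Translate the right side by $-x$ and integrate in $x$. This gives
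$$Q[G;\,|V|\le\delta]=Q[G\,m_\delta/m_R;\,|V|\le R].\tag{3.1}$$
Recall that $Z_\ell(0)$ equals $\ell$ in the Lévy case, and is $\kappa$ times a Poisson variable of mean $\ell/\kappa$ for walks.

(a) Take $G=1\{1/4\le z^*\le2b,\ \int z\ge T\}$ and $R=1$. By Lemma 2.1(d), the integral in (a) is at most the left side of (3.1), up to a negligible error. On the right side, the clocks $\ell>3b$ contribute negligibly.

When $G=1$ we have $m_\delta/m_1\le\min(1,C\delta/m_1)$. By (2.4),
$$\mathbb P(G(Z_\ell)=1,\ |V|\le1,\ m_1<cr)\le Cr^3\qquad(\delta\le r\le1).$$
Hence $\mathbb E[G(m_\delta/m_1)^2;|V|\le1]\le C\delta^2$. Also $\mathbb EG(Z_\ell)\le\mathbb P(L_T^*\le2b)\le Ce^{-cT}$. Cauchy–Schwarz proves (a).

(b) Let $G$ be the indicator that $3/4\le z^*\le b/2$, that $\int z\ge1/b$, and that $z\ge5/8$ within distance $\delta$ of $V(z)$. Choose $R$ large, and then $b$ large. By Lemma 2.1(c),(d) and (2.4),
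$$\mathbb P(G(Z_\ell)=1,\ |V(Z_\ell)|\le R)\ge1/2\qquad(1\le\ell\le2).$$
So the right side of (3.1) is at least $c\delta$. On the left side $5/8\le z(0)\le b/2$, so clocks outside $[1/2,b]$ contribute negligibly. ∎

## 4. Stability of the favourite point

We show that a profile which nearly has its maximum in $I$ can be changed, at small cost, into one with a clear maximum near $I$. The change consists mainly of deleting excursions of the following kind.

**Lemma 4.1.** *There are $c_0,C_0>0$ and $\varepsilon\in(0,1/4)$ such that the following holds. If $\varepsilon r_k\ge\delta$ and $r_{k+1}\le|x|\le r_k$, then the excursions satisfying*
$$e\ge c_0v_k\text{ on }[x-\varepsilon r_k,x+\varepsilon r_k],\qquad e\le C_0v_n\text{ on }I,\qquad\zeta\le C_0r_kv_k$$
*have $\nu$-measure at least $c/v_k$.*

*Proof.* Condition $\nu$ on $\{T_x<\zeta\}$, which has measure $1/h(x)\asymp1/v_k$. Then $e(x)$ is exponential or geometric with mean $h(x)$, so $e(x)\ge h(x)/2$ with probability at least $1/8$. Apply Lemma 2.1(d), centred at $x$, after time $T_x$, with $\lambda=h(x)/2$. For small $\varepsilon$ and $c_0$, the first condition then has probability at least $1/10$.

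By Lemma 2.1(c) and (2.1), the third condition fails with small probability when $C_0$ is large.

Put $\lambda=C_0v_n/2$. If the second condition fails, some point of $I$ gains local time more than $\lambda$ either after $T_x$ or before $T_x$. The first possibility has probability at most $\mathbb P_x(\Omega(\lambda,\delta)\ge\lambda)\le Ce^{-cC_0}$.

For the other possibility, Lemma 2.1(d) gives $\mathbb P(\max_IZ_{\lambda/2}>\lambda)\le1/2$. Hence $\nu(\max_Ie>\lambda)\le2/\lambda$. When the maximal local time in $I$ first exceeds $\lambda$, the excursion is in $I$. By Lemma 2.1(b), it then reaches $x$ before $0$ with probability at most $Cv_n/h(x)$. The conditional probability of this possibility is therefore at most $Cv_n/\lambda\le C/C_0$. Take $C_0$ large. ∎

Fix $\theta\in(0,1]$ and put $s=\theta/n^2$. Let
$$F_r=\{z:\ z(x)\le z^*-v(r)\text{ for all }|x|>r\}.$$

**Proposition 4.2.** *There are constants $n_0,C_1$, independent of $\theta$, such that the following holds for large $n$. Let $\ell\in[1/2,b]$, $T\in\mathbb R$, and $0\le\omega_k\le\sigma_k$ for $1\le k\le n$. Write $M=\max_IZ_\ell$, and let $E$ be the event that*
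$$\tau_\ell\ge T,\qquad Z_\ell^*\le M+2s,\qquad Z_\ell\le M+\omega_k\text{ on }[-r_k,r_k]\quad(1\le k\le n).$$
*Then*
$$\mathbb P(E)\le C_1\exp\Big(C_1n\sum_{k=1}^n\frac{\omega_k^2}{v_k}\Big)\,\mathbb P\big(Z_{\ell+3s}\in F_{2^{n_0}\delta},\ \tau_{\ell+3s}\ge T-\tfrac1n\big)^{1-1/n}+\delta^3.$$

*Proof.* Put $m=n-n_0$ and $F=\{z\in F_{r_m}:\int z\ge T-1/n\}$.

*Step 1: adding a small profile.* Let $k_0$ be the largest $k\le n$ with $v_k\ge A_0s$, where $A_0$ is a large constant. Then $k_0=O(\log n)$, and $r_k,v_k\le Cs$ for $k_0\le k\le n$.

Let $D$ be an independent copy of $Z_{3s}$, and put $\omega_k'=\sup_{|x|\le r_k}|D(x)-3s|$. With probability at least $1/2$,
$$D=0\text{ outside }[-r_{k_0},r_{k_0}],\qquad\sum_{k=k_0}^n\omega_k'^2/v_k\le Cns.\tag{4.1}$$
The first property follows from Lemma 2.1(c). For the second, take $\lambda=A_1s$ with $A_1$ large. With probability at least $0.9$ we have $\Omega(\lambda,r_{k_0})<\lambda-3s$, and then $\omega_k'\le\Omega(\lambda,r_k)$ for all $k\ge k_0$. Now use $\mathbb E\,\Omega(\lambda,r_k)^2\le Csv_k$ and Markov's inequality.

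The sum $Z_\ell+D$ has the law of $Z_{\ell+3s}$. So there is a deterministic profile $d$ satisfying (4.1) such that
$$\mathbb P(Z_\ell+d\in F)\le2\,\mathbb P(Z_{\ell+3s}\in F).\tag{4.2}$$
From now on $\omega_k'$ refers to $d$.

*Step 2: deleting excursions.* In the rest of the proof $k_0\le k<m$, and $2^{n_0}\varepsilon\ge1$. Cover $\{r_{k+1}\le|x|\le r_k\}$ by boundedly many intervals $J$ of the kind in Lemma 4.1. For each $J$, choose a set $\mathcal C_J$ of excursions with the three properties of that lemma and with $\nu(\mathcal C_J)=c_1/v_k$. Since $\sum_{i\le k}1/v_i\le C/v_k$, for small $c_1$ these sets can be chosen successively to be disjoint.

The numbers $N_J$ of excursions in $\mathcal C_J$ up to clock $\ell$ are independent Poisson variables. Their means are $\mu_J=c_1\ell/v_k\ge cn^2$. Outside an event of probability at most $\delta^3$, we have $N_J\ge\mu_J/2$ for all $J$.

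Define
$$\phi_k=\omega_k+2\omega_k'+v_m,\qquad W^2=\frac1n+\sum_k\frac{\phi_k^2}{v_k},\qquad\Delta=\sigma_nW,\qquad j_k=\Big\lceil\frac{\phi_k+\Delta}{c_0v_k}\Big\rceil.$$
By (4.1) and geometric summation,
$$\sum_kj_k^2v_k\le CW^2\le\frac Cn+C\sum_k\frac{\omega_k^2}{v_k}.\tag{4.3}$$
Also $\phi_k\le C\sigma_k\le C/n$ and $\Delta\le C\sqrt n\,\sigma_n$. Therefore $j_kv_k\le C/n$, and in particular $j_k\le\mu_J/4$.

For each $J$ at scale $k$, delete the last $j_k$ excursions in $\mathcal C_J$. Call the resulting profile $\widetilde Z$. The total duration deleted is at most $C\sum j_kv_kr_k\le1/n$. By Cauchy–Schwarz, the local time deleted at any point of $I$ is at most
$$Cv_n\sum_kj_k\le C\Big(\frac{\sigma_n}{\sigma_m}+\frac{v_n}{v_m}\Big)\Delta+Cnv_n\le\Delta,$$
provided $n_0$, and then $n$, are large.

Suppose $E$ occurs. Then
$$\max_I(\widetilde Z+d)\ge M':=M+3s-\omega_n'-\Delta.$$
For $r_{k+1}\le|x|\le r_k$,
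$$(\widetilde Z+d)(x)\le M+\omega_k-(\phi_k+\Delta)+3s+\omega_k'\le M'-v_m.$$
For $|x|>r_{k_0}$ we have $(\widetilde Z+d)(x)\le M+2s\le M'-v_m$, because $\omega_n'$, $\Delta$ and $v_m$ are exponentially small in $n$. Thus $\widetilde Z+d\in F$.

*Step 3: the cost of deletion.* Given the counts, the excursions in each class are independent and identically distributed. Lowering a Poisson$(\mu)$ count by $j$ therefore introduces the likelihood ratio
$$R(N)=\frac{\mu^j}{(N+1)\cdots(N+j)},$$
where $N$ is the new count. On $\{N\ge\mu/4\}$,
$$R(N)^n\le\frac{\mu^{nj}}{(N+1)\cdots(N+nj)}\Big(1+\frac{4nj}\mu\Big)^{nj}.$$
The fraction has expectation at most $1$ under the Poisson$(\mu)$ law. Hence $\mathbb E[R(N)^n;N\ge\mu/4]\le e^{4n^2j^2/\mu}$. Hölder's inequality and independence give
$$\begin{aligned}\mathbb P(E)-\delta^3&\le\mathbb E\Big[1\{Z_\ell+d\in F\}\prod_JR_J(N_J)1\{N_J\ge\mu_J/4\}\Big]\\&\le\exp\Big(Cn\sum_kj_k^2v_k\Big)\,\mathbb P(Z_\ell+d\in F)^{1-1/n}.\end{aligned}$$
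Now use (4.2) and (4.3). ∎

**Proposition 4.3.** *For normalized $X$ and any positive $\delta\in[r_*,1/2]$,*
$$\mathbb P\big(\mathcal V_t\cap[-\delta,\delta]\ne\emptyset\text{ for some }t\text{ with }t\ge1\text{ or }L_t^*\ge1\big)\le C\delta\log^2(1/\delta).$$

*Proof.* We first show that, for $T\ge0$,
$$\mathbb P\big(\mathcal V_t\cap I\ne\emptyset\text{ for some }t\ge T\text{ with a clock value in }[1,2]\big)\le C\delta\log^2(1/\delta)e^{-cT}+C\delta^2.\tag{4.4}$$
We may assume $\delta=2^{-n}$ with $n$ large. For $\ell\in[1/2,2]$, let $E_\ell$ be the same event with $(\ell,\ell+s]$ in place of $[1,2]$.

Use primes for the process after $\tau_\ell$, which is independent of $Z_\ell$. Put $\omega_k=2\Omega'(2s,r_k)$. By Lemma 2.1(d), outside a negligible event we have $\omega_k\le\sigma_k$ for all $k\le n$ and $\max_IZ_3\le4$. Assume these inequalities.

On $E_\ell$ we can write $L_t=Z_\ell+L'_{t'}$, where $t'$ has a clock value $u\le s$. We have $L'_{t'}\le u+\omega_n/2\le2s$ on $I$, and $L'_{t'}\ge u-\omega_k/2$ on $[-r_k,r_k]$. Since $L_t$ has a maximizer in $I$, the profile $Z_\ell$ satisfies the two local time conditions of Proposition 4.2. Moreover $L_t^*\le4$, so either $\tau_\ell\ge T/2$ or $(L'_{T/2})^*\le4$.

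Condition on the primed process and apply Proposition 4.2. The cost factor is $\Xi=\exp(C_1n\sum\omega_k^2/v_k)$. With $W_k=\Omega'(2s,r_k)/\sqrt{2sv_k}$, convexity gives
$$\mathbb E\,\Xi^2=\mathbb E\exp\Big(\frac{16C_1\theta}n\sum_{k=1}^nW_k^2\Big)\le\max_k\mathbb Ee^{16C_1\theta W_k^2}\le C,$$
once $\theta$ is fixed small enough. No independence between scales is needed here.

Put $p(\ell,T)=\mathbb P(|V(Z_\ell)|\le2^{n_0}\delta,\ \tau_\ell\ge T)$. Cauchy–Schwarz and (2.3) yield
$$\mathbb P(E_\ell)\le Cp(\ell+3s,T/2-1)^{1-1/n}+Ce^{-cT}p(\ell+3s,0)^{1-1/n}+C\delta^3.$$
By Jensen's inequality, Lemma 3.1(a) and $\delta^{-1/n}=2$,
$$\int_{1/2}^2\mathbb P(E_\ell)\,d\ell\le C\delta e^{-cT}+C\delta^3.$$
On the event in (4.4), $E_\ell$ occurs for a set of $\ell$ of measure at least $s$. Dividing by $s$ proves (4.4).

Now let $\delta$ be small. For each integer $j$ with $2^j\ge v(\sqrt\delta)$, choose $\rho_j\ge\sqrt\delta$ with $v(\rho_j)=2^j$. Apply (4.4) after rescaling by $\rho_j$. The times $t\ge1$ with clock value at least $2v(\sqrt\delta)$ contribute at most
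$$C\sum_j\Big[\frac\delta{\rho_j}\log^2\Big(\frac{\rho_j}\delta\Big)e^{-c/(2^j\rho_j)}+\frac{\delta^2}{\rho_j^2}\Big]\le C\delta\log^2(1/\delta).$$
For smaller clock values, $\max_IL_t\le3v(\sqrt\delta)$ outside a negligible event. A favourite in $I$ at such a time $t\ge1$ forces $L_1^*\le3v(\sqrt\delta)$. This has negligible probability, by (2.3) rescaled by $\sqrt\delta$.

Finally, suppose $L_t^*\ge1$ and $\mathcal V_t$ meets $I$. Outside a negligible event, the clock value of $t$ is then at least $1/2$. Sum (4.4) with $T=0$ over $j\ge-1$. ∎

## 5. Decorrelation

Put
$$\mathcal K=\{k\in4\mathbb Z:n/2\le k\le3n/4\},\qquad\eta=n\sigma_n.$$
For $k\in\mathcal K$, the quantities $\sigma_k$, $\eta/\sigma_k$ and $\kappa/v_k$ are exponentially small in $n$.

Let $S_\ell$ denote either $\tau_\ell$ or $\inf\{t:\max_IL_t>\ell\}$. We need both choices. The starting point $z$ is arbitrary. The event $G_0=\{\Omega(3b,\delta)<\eta\}$ fails with probability at most $Ce^{-cn^2}$. On $G_0$, for $\eta\le\ell\le b$,
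$$\tau_{\ell-\eta}\le S_\ell\le\tau_{\ell+\eta},\qquad\big|\max_IL_{S_\ell}-\ell\big|\le\eta.\tag{5.1}$$

Take $\mathcal A\subset\mathcal K$ and points $x_k\in[r_k/2,2r_k]$ for $k\in\mathcal A$. For $\mathcal A'\subset\mathcal A$, Lemma 2.1(b) shows that $f=\sum_{k\in\mathcal A'}e(x_k)/\sigma_k$ satisfies $\nu(f^2)\le C|\mathcal A'|$. So (2.2) and a union bound give, for $A>0$,
$$\mathbb P_z\big(Z_\ell(x_k)\le\ell-A\sqrt\ell\,\sigma_k\text{ for at least half of the }k\in\mathcal A\big)\le2^{|\mathcal A|}e^{-cA^2|\mathcal A|}.\tag{5.2}$$

### 5.1 A loop decomposition

The intervals $J_k=[x_k-r_k/4,x_k+r_k/4]$ are disjoint from one another and from $I$. A *visit* begins when $X$ hits one of the $x_k$, and ends when it next leaves $J_k$. We then wait for the next visit. The *loop* of a visit is its part before the last passage at $x_k$. Let $\mathcal G$ be generated by the path with all loops erased, together with the clock at $0$.

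A visit consists of excursions from $x_k$, up to the first one that leaves $J_k$. That excursion is independent of the preceding ones. By the strong Markov property, the loops are therefore independent of each other and of $\mathcal G$.

The local time at $x_k$ during a visit is exponential, or geometric on $\{\kappa,2\kappa,\dots\}$ for walks. Its mean is $g_k\asymp v_k$, by Lemma 2.1(c). Loops carry no local time in $I$. Hence the number $M_k$ of visits to $x_k$ before $S_\ell$ is $\mathcal G$-measurable.

Concatenate the loops at $x_k$, and let $U_k(y)$ be the profile of the excursions completed by local time $y$ at $x_k$. We obtain
$$L_{S_\ell}=R+\sum_{k\in\mathcal A}U_k(\Lambda_k-\kappa M_k),\qquad\Lambda_k=L_{S_\ell}(x_k).\tag{5.3}$$
The terms have the following properties.

- The profile $R$ is $\mathcal G$-measurable, and $R(x_k)=\kappa M_k$.
- Each $U_k$ is nondecreasing and right-continuous, and vanishes outside $J_k$.
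- Given $\mathcal G$, all the $U_k$ and $\Lambda_k$ are independent.
- Given $\mathcal G$, $\Lambda_k$ is a sum of $M_k$ independent exponential or geometric variables of mean $g_k$.

Call $k$ *regular* if $M_kg_k\ge\ell-A\sqrt\ell\,\sigma_k$.

**Lemma 5.1.** *Fix a sufficiently large $A$. For large $n$ and $n^{-3}\le\ell\le b$, the following hold.*

*(a) At least half of the $k\in\mathcal A$ are regular, except with probability at most $e^{-A|\mathcal A|}$.*

*(b) If $k$ is regular, $y\le\ell+A\sqrt\ell\,\sigma_k$ and $w\ge\sigma_k/n^2$, then*
$$\mathbb P_z(\Lambda_k\le y-w\mid\mathcal G)\le e^{-c_Aw/(\sqrt\ell\,\sigma_k)}\,\mathbb P_z(\Lambda_k<y\mid\mathcal G).$$

*(c) $\mathbb P\big(Z_\ell(x_k)\le\ell+(A-1)\sqrt\ell\,\sigma_k\text{ for all }k\in\mathcal A\big)\le2e^{-c_A|\mathcal A|}$.*

*Proof.* (a) If $k$ is not regular, then $\operatorname{Var}(\Lambda_k\mid\mathcal G)\le M_kg_k^2\le C\ell v_k$. By Chebyshev's inequality, $\Lambda_k\le\ell-\frac A2\sqrt\ell\,\sigma_k$ with conditional probability at least $1/2$. These events are conditionally independent. By (5.1), and (5.2) at clock $\ell-\eta$, the exceptional probability is at most
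$$2^{|\mathcal A|}\big(2^{|\mathcal A|}e^{-cA^2|\mathcal A|}+Ce^{-cn^2}\big).$$
This proves (a).

(b) Write $\sigma=\sqrt\ell\,\sigma_k$ and $g=g_k$. Then $g\ell\asymp\sigma^2$ and $\kappa\ll g\ll\sigma\ll\ell$. Let $p$ be the conditional density of $\Lambda_k$, with respect to Lebesgue measure or $\kappa$ times counting measure. The gamma and negative binomial formulas give, on the support,
$$\frac{p(y+\kappa)-p(y)}{\kappa\,p(y)}=\frac{(M_k-1)g-y}{g\,(y-(M_k-1)\kappa)},$$
where the left side means $p'/p$ if $\kappa=0$.

For $y\le\ell-(A+2)\sigma$ this ratio is at least $c/\sigma$. For all $y\le\ell+A\sigma$ it is at least $-C_A/\sigma$. Indeed, if the numerator is negative, then $y\ge\ell/2$ and the denominator is at least $gy/2$. Consequently
$$p(x)\le C_Ae^{-c(y-x)/\sigma}p(y)\qquad(x\le y\le\ell+A\sigma).$$
Thus $p(y)\ge(c_A/\sigma)\,\mathbb P_z(\Lambda_k\le y\mid\mathcal G)$ in this range. Integrate this inequality, or iterate it on the lattice, over an interval of length $w\gg\kappa$.

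(c) Use (a) and conditional independence, and apply (b) with $y=\ell+A\sigma$ and $w=\sigma$. ∎

### 5.2 The two-time estimate

Let $B_\ell$ be the event that all maximizers of $L_{S_\ell}$ lie in $I$.

**Proposition 5.2.** *For either choice of $S$, every $z$, and $0<\ell<\ell'$ with $\ell'\in[1/2,b]$,*
$$\mathbb P_z(B_\ell\cap B_{\ell'})\le Ce^{-cn\sqrt{\ell'-\ell}}\,\mathbb P_z(B_\ell)+C\delta^3.$$
*If $\ell\le\ell'/2$, then $B_\ell$ may be replaced by any event determined by the history up to clock $\ell$.*

*Proof.* We may assume $\ell'-\ell\ge n^{-2}$. Put
$$\ell_1=\max(\ell,\ell'/2)+\eta,\qquad u=\ell'-\eta-\ell_1\asymp\ell'-\ell,\qquad w_k=\sqrt u\,\sigma_k.$$
Take $\mathcal A=\mathcal K$, and let $x_k$ be a point of the state space nearest to $r_k$. For a large constant $C_2$, define the set of scales that contain a close competitor:
$$\mathcal T=\{k\in\mathcal K:\max_{J_k}Z_{\ell_1}\ge\ell_1-C_2w_k\}.$$
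For $k\in\mathcal T$, let $y_k\in J_k$ attain this maximum.

The profile $D=Z_{\ell'-\eta}-Z_{\ell_1}$ is independent of the history up to clock $\ell_1$, and has the law of $Z_u$ under $\mathbb P$. On $B_{\ell'}\cap G_0$, (5.1) gives $Z^*_{\ell'-\eta}\le\ell'+\eta$. Hence
$$D(y_k)\le u+(C_2+1)\sqrt u\,\sigma_k\qquad(k\in\mathcal T).$$
Apply Lemma 5.1(c) to $D$, with the set $\mathcal T$ and the points $y_k$. We get
$$\mathbb P_z(B_\ell\cap B_{\ell'})\le2\,\mathbb E_z\big[e^{-c|\mathcal T|};\ B_\ell,\ S_\ell\le\tau_{\ell_1}\big]+C\delta^3.\tag{5.4}$$

Suppose first that $\ell\le\ell'/2$. Then $u\ge1/5$. By (5.2), for large $C_2$ we have $|\mathcal T|\ge|\mathcal K|/2$ outside a negligible event. This proves the claim. The argument applies equally to any event determined by the history up to clock $\ell$.

Now suppose $\ell>\ell'/2$. Use (5.3), and let $\mathcal G'$ be generated by $\mathcal G$ and all the $U_k$. Put $M=\max_IR=\max_IL_{S_\ell}$. Outside a negligible event, the following $\mathcal G'$-measurable properties hold.

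1. $|M-\ell|\le\eta$.
2. At least half of the $k\in\mathcal K$ are regular, for a large fixed $A$.
3. $U_k(y+w)-U_k(y)\le Cw$ everywhere, for $k\in\mathcal K$, $w\ge\sigma_k/n^2$ and $0\le y\le y+w\le2b$.

The first two follow from (5.1) and Lemma 5.1(a). For the third, put $w_0=\sigma_k/n^2$. An increment of $U_k$ of length $w_0$ can be realized as a subsum of the excursions from $x_k$ in a clock interval of length $4w_0$. For walks this holds outside an event of probability $Ce^{-cw_0/\kappa}$. By Lemma 2.1(d), the increment is at most $8w_0$ everywhere, except with probability $Ce^{-cw_0/v_k}$. Since $w_0/v_k$ is exponentially large in $n$, a union bound over a grid of mesh $w_0$ proves property 3.

Assume properties 1–3. Define the $\mathcal G'$-measurable thresholds
$$\beta_k=\inf\Big\{y\ge0:\max_{J_k}\big[R+U_k((y-\kappa M_k)^+)\big]\ge M\Big\}.$$
Evaluating at $x_k$ shows that $\beta_k\le M+\kappa\le\ell+A\sqrt\ell\,\sigma_k$.

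The event $B_\ell$ is the intersection of a $\mathcal G'$-measurable event with $\bigcap_k\{\Lambda_k<\beta_k\}$. So the $\Lambda_k$ remain independent given $\mathcal G'$ and $B_\ell$. By Lemma 5.1(b), each regular $k$ has conditional probability at least $c\sqrt u$ of satisfying $\Lambda_k>\beta_k-w_k$.

When this happens, property 3 gives $\max_{J_k}L_{S_\ell}\ge M-Cw_k$. If also $S_\ell\le\tau_{\ell_1}$, then $k\in\mathcal T$, provided $C_2$ is large. The expectation in (5.4) is therefore at most
$$(1-c\sqrt u)^{|\mathcal K|/2}\,\mathbb P_z(B_\ell)+C\delta^3.$$
This proves the proposition. ∎

## 6. Proofs of Theorems 1 and 2

Return to the original process. Fix $b$ so that Lemma 3.1(b) holds with $b-1$, and put $\lambda_0=4b$. For integers $i$, which must be large if $r_*=1$, choose $\rho_i$ with $v(\rho_i)=\lambda_0^i$. Put $t_i=\rho_iv(\rho_i)$, so that $a(t_i)\asymp\rho_i$.

For $\delta=2^{-n}$ and a large constant $C_3$, define
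$$\Theta_i=\int_{1/2}^b1\big\{Z_{\ell\lambda_0^i}\in F_{\delta\rho_i},\ \ t_i/C_3\le\tau_{\ell\lambda_0^i}\le C_3t_i\big\}\,d\ell.$$

**Lemma 6.1.** *Let $n$ be large. For any $m\le n^2$ consecutive indices $i$ with $\delta\rho_i\ge2^{n_0}r_*$,*
$$\mathbb P\Big(\sum_i\Theta_i>0\Big)\ge cm\delta n^2.$$

*Proof.* Rescale by $\rho_i$. Apply Lemma 3.1(b) with radius $2^{-n_0}\delta$, and then Proposition 4.2 with all $\omega_k=0$. Jensen's inequality gives
$$\int_{1/2}^b\mathbb P(Z_\ell\in F_\delta,\ \tau_\ell\ge1/(2b))\,d\ell\ge c\delta.$$
By Lemma 3.1(a), imposing $\tau_\ell\le C_3$ removes at most half of this lower bound when $C_3$ is large. The same lemma gives the matching upper bound. So $\mathbb E\Theta_i\asymp\delta$.

Use Proposition 5.2 with $S_\ell=\tau_\ell$. Since $\int_0^\infty e^{-cn\sqrt u}\,du=C/n^2$, we get $\mathbb E\Theta_i^2\le C\delta/n^2$.

For $i<j$, rescale by $\rho_j$. Then $\Theta_i$ is determined by the history up to clock $1/4$. The last assertion of Proposition 5.2 gives $\mathbb E\Theta_i\Theta_j\le C\delta e^{-cn}$.

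Thus $\sum\Theta_i$ has mean at least $cm\delta$ and second moment at most $Cm\delta/n^2$. Apply Cauchy–Schwarz. ∎

**Proof of Theorem 1.** The upper bound is Proposition 4.3, after rescaling by $a(t)$.

For the lower bound, choose $i$ with $C_3t\le t_i\le Ct$. Apply Lemma 6.1 with $m=1$ and with the largest dyadic $\delta$ such that $\delta\rho_i\le r$. ∎

**Proof of Theorem 2.** We treat $t\to\infty$ first.

*Convergent integral.* Fix $A\ge1$ and put $\delta_j=A(f(2^j)+j^{-2})$. Then $\sum\delta_j\log^2(1/\delta_j)<\infty$. By Theorem 1 and Borel–Cantelli, almost surely for all large $j$,
$$|V_t|>\delta_ja(2^j)\ge cA\,a(t)f(t)\qquad(2^j\le t\le2^{j+1}).$$
Let $A\to\infty$.

*Divergent integral.* Put $f_q=f(\exp(C_42^q))$, where $C_4$ is a large constant. Monotonicity gives $\sum2^qq^2f_q=\infty$.

Fix $\varepsilon>0$. Let $\delta_q$ be the largest power of $2$ not exceeding $\min(\varepsilon f_q,2^{-q})$. Retain only those large $q$ for which $\delta_q\ge4^{-q}$. The sum over the retained $q$ still diverges:
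$$\sum_q2^qq^2\delta_q=\infty.\tag{6.1}$$

For each retained $q$, take $\lfloor2^q/(2q^2)\rfloor$ disjoint blocks of $2q^2$ consecutive indices in $[2^q,2^{q+1})$. Consider a block beginning at $i_0$, and put $\ell_0=\lambda_0^{i_0}$. Call the block *successful* if the process restarted at clock $\ell_0$ has $\Theta_i>0$, with $\delta=\delta_q$, for some $i$ in the second half of the block.

By Lemma 6.1, success has probability at least $cq^4\delta_q$. It depends only on the excursions with clock in $(\lambda_0^{i_0},\lambda_0^{i_0+2q^2}]$, so different blocks are independent. By (6.1), infinitely many blocks are successful almost surely.

It remains to restore the initial part of the path. Choose $r$ with $v(r)=\ell_0\lambda_0^{q^2/4}$. By Lemma 2.1(c),(d), outside an event of probability $C\lambda_0^{-q^2/4}$, the profile $Z_{\ell_0}$ vanishes outside $[-r,r]$ and
$$\tau_{\ell_0}\le rv(r),\qquad Z_{\ell_0}^*\le\ell_0\lambda_0^{q^2/2}.$$
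These probabilities are summable over all blocks. So the bounds hold for all but finitely many blocks.

In a successful block, the margin in the definition of $F_{\delta_q\rho_i}$ is
$$v(\delta_q\rho_i)\ge c4^{-q}\ell_0\lambda_0^{q^2}>Z^*_{\ell_0}.$$
Also $rv(r)\le Ct_i$. Hence the original process has $\mathcal V_t\subset[-\delta_q\rho_i,\delta_q\rho_i]$ at some time $t\asymp t_i$. If $C_4$ is large, then $t\le\exp(C_42^q)$, and so $|V_t|\le C\varepsilon\,a(t)f(t)$. Let $\varepsilon\to0$.

*Small times.* Here $r_*=0$, by §2.1. In the convergent case use the time intervals $[2^{-j-1},2^{-j}]$. In the divergent case take the blocks in $[-2^{q+1},-2^q)$, so that $1/t\le\exp(C_42^q)$. All estimates are unchanged. ∎

## 7. Proof of Theorem 3

Put
$$H_\ell=\inf\{t:L_t^*>\ell\},\qquad Y_\ell=X_{H_\ell}.$$
For all but countably many $\ell$, the function $H$ is continuous at $\ell$ and $X$ is continuous at $H_\ell$. For such $\ell$, every favourite point at time $H_\ell$ gains local time immediately before $H_\ell$. Therefore $\mathcal V_{H_\ell}=\{Y_\ell\}$. For an unscaled walk this holds for every non-integer $\ell$.

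**Lemma 7.1.** *Let $X$ be a normalized walk or Lévy process, and let $\delta=2^{-n}\ge r_*$. For almost all $(\ell,\ell')$ with $0<\ell<\ell'$ and $\ell'\in[1/2,4]$,*
$$\mathbb P(|Y_\ell-Y_{\ell'}|\le\delta/2)\le Ce^{-cn\sqrt{\ell'-\ell}}.$$

*Proof.* Outside a negligible event, $H_{\ell'}\le\tau_5$. So Lemma 2.1(c) gives $\mathbb P(|Y_{\ell'}|>1/\delta)\le C\delta^c$.

Take intervals of radius $\delta$ centred at a maximal $\delta/2$-separated set of states in $[-1/\delta,1/\delta]$. There are $O(\delta^{-2})$ of them, and they have bounded overlap. If $|Y_{\ell'}|\le1/\delta$ and $|Y_\ell-Y_{\ell'}|\le\delta/2$, both points lie in the interior of one such interval $I$.

Apply Proposition 5.2, translated to $I$, with $S_\ell=\inf\{t:\max_IL_t>\ell\}$. For non-exceptional $\ell$, the event $\{Y_\ell\in\operatorname{int}I\}$ implies $B_\ell$, and $B_\ell$ implies $Y_\ell\in I$. In both cases $S_\ell=H_\ell$.

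Summing over $I$ gives the bound $Ce^{-cn\sqrt{\ell'-\ell}}+C\delta^c$. The second term is absorbed by decreasing $c$. ∎

We also use the following observation.

**Restart principle.** Suppose $x$ lies in a closed interval $I$ and $x\in\mathcal V_t$. Erase the path before it first hits $I$. This leaves the local time at $x$ unchanged and does not increase any other local time. So $x$ is a favourite point of the restarted path, with the same local time.

**Upper bound.** Let $X$ be a walk, let $\ell=2^j$ be large, and choose $\rho$ with $v(\rho)=\ell$. By the restart principle, the strong Markov property and Proposition 4.3,
$$\mathbb P\big(x\in\mathcal V_u\text{ for some }u\text{ with }\ell\le L_u^*\le2\ell\big)\le\mathbb P(T_x\le H_{2\ell})\,\frac{C\log^2\rho}\rho.$$

Now count the time spent at $x$ during $[T_x,T_x+\rho\ell]$, and use (2.3). This gives
$$\sum_x\mathbb P(T_x\le H_{2\ell})\;\mathbb EL_{\rho\ell}(0)\le\mathbb EH_{2\ell}+\rho\ell\le C\rho\ell.$$
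By Lemma 2.1(c), $\sum_x\mathbb P(T_x\le H_{2\ell})\le C\rho$.

So the expected number of sites that are favourite while $L^*\in[2^j,2^{j+1}]$ is at most $Cj^2$. Bounded levels contribute $O(1)$, by (2.3). Since $L_t^*\le t$, summing over $j\le\log_2t$ gives $\mathbb E\mathcal N(t)\le C(\log t)^3$.

**Lower bound.** Let $t$ be large and put $R=t^{c_5}$, with $c_5>0$ small. By (2.1) and (2.3), $H_{R^2}\le t$ outside an event of probability $O(1/t)$. Consider the measure
$$\pi(\{x\})=\int_R^{R^2}1\{Y_\ell=x\}\,\frac{d\ell}\ell,$$
which has total mass $\log R$.

For $R\le\ell<\ell'\le R^2$, rescale so that $\ell'\in[1,2]$. Apply Lemma 7.1 with $\delta$ comparable to the lattice spacing. Then $n\asymp\log R$, and
$$\mathbb P(Y_\ell=Y_{\ell'})\le C\exp\big(-c\log R\,\sqrt{1-\ell/\ell'}\big).$$
Integration gives $\mathbb E\sum_x\pi(\{x\})^2\le C/\log R$.

On $\{H_{R^2}\le t\}$, the measure $\pi$ charges at most $\mathcal N(t)$ sites. By Cauchy–Schwarz,
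$$\frac1{\mathcal N(t)}\le\frac{\sum_x\pi(\{x\})^2}{(\log R)^2}.$$
Hence $\mathbb E[1/\mathcal N(t)]\le C(\log t)^{-3}$.

For the almost sure bounds, apply Markov's inequality and Borel–Cantelli along $t=\exp(2^q)$, and use the monotonicity of $\mathcal N$. ∎

## 8. Proof of Theorem 4

**(a)** By §2.1 we may assume $r_*=0$. Fix $\ell_0>0$. The restart principle and Proposition 4.3 show that every sufficiently short closed interval $I$ satisfies
$$\mathbb P(\mathcal V_t\cap I\ne\emptyset\text{ for some }t\text{ with }L_t^*\ge\ell_0)\le C(\ell_0)\,|I|\log^2(1/|I|).$$
Sum over covers of $K$, and then let $\ell_0\to0$.

**(b)** We may assume that $X$ is normalized. Put $\gamma=1/(\alpha-1)\ge1$. By scaling, $(Y_{\lambda\ell})_\ell$ has the law of $(\lambda^\gamma Y_\ell)_\ell$, and polarity is invariant under dilations.

The measure $\mu$ has no atoms. Restrict it to a short interval away from $0$ and renormalize. Replacing $X$ by $-X$ if necessary, we may assume that this interval is positive.

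We have $\mathbb P(Y_1>0)>0$. Indeed, after hitting $1$, the process can with positive probability accumulate any prescribed local time there before leaving $[1/2,3/2]$. Choose $y_0>0$ in the support of the law of $Y_1$. After a dilation, $\mu$ is supported in $(2y_0,3y_0)$.

Let $u_r$ be the uniform probability density on $[-r,r]$. For small $\varepsilon$, the density $\varphi=\mu*u_\varepsilon$ is supported in $[2y_0,3y_0]$. For a small fixed $t_0>0$, put
$$J=1\Big\{\sup_{t\le t_0}|X_t|<y_0\Big\}\int_1^4\varphi(Y_\ell)\,d\ell.$$

*First moment.* By scaling,
$$\mathbb EJ\ge\mathbb E\Big[\int_1^4\varphi(\ell^\gamma Y_1)\,d\ell;\ |Y_1-y_0|\le y_0/5,\ \sup_{t\le t_0}|X_t|<4^{-\gamma}y_0\Big]\ge c.$$
Here $t_0$ is chosen so that the event has positive probability. The constant $c$ does not depend on $\varepsilon$.

*Second moment.* Put $\mathcal E(r)=\|\mu*u_r\|_2^2$. For $r'\le r$ we have $u_r\le2u_r*u_{r'}$, and so $\mathcal E(r)\le4\mathcal E(r')$. Also $\mathcal E(r)\le(2r)^{-1}(\mu\otimes\mu)(|x-y|\le2r)$. Thus (1.2) implies
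$$\sum_{m\ge1}m^{-3}\mathcal E(2^{-m})<\infty.\tag{8.1}$$

Let $\Phi(x)=\int\varphi(y)\varphi(x+y)\,dy$. Then $\int_{-r}^r\Phi\le4r\|\varphi*u_r\|_2^2\le4r\,\mathcal E(r)$. Hence
$$\int_1^2\Phi(\lambda^\gamma x)\,d\lambda\le C\,\mathcal E(|x|)\qquad(x\ne0).\tag{8.2}$$

On the event in the definition of $J$, the support of $\varphi$ receives no local time before $t_0$. As in the restart principle, $J\le\int_1^4\varphi(X_{t_0}+Y'_\ell)\,d\ell$, where $Y'$ is built from the increments after $t_0$. The variable $X_{t_0}$ is independent of $Y'$ and has a bounded density. Therefore
$$\mathbb EJ^2\le C\,\mathbb E\iint_{[1,4]^2}\Phi(Y_\ell-Y_{\ell'})\,d\ell\,d\ell'\le C\,\mathbb E\iint_{[1/2,4]^2}\mathcal E(|Y_\ell-Y_{\ell'}|)\,d\ell\,d\ell'.$$
For the second inequality, scale the levels by $\lambda\in[1,2]$, average over $\lambda$, and use (8.2).

By Lemma 7.1, the expected measure of the pairs $(\ell,\ell')$ with $|Y_\ell-Y_{\ell'}|\le2^{-2^j}$ is at most $C4^{-j}$. In particular $Y_\ell\ne Y_{\ell'}$ for almost all pairs. It follows that
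$$\mathbb EJ^2\le C+C\sum_j4^{-j}\mathcal E(2^{-2^{j+1}})\le C+C\sum_mm^{-3}\mathcal E(2^{-m}).$$
By (8.1), this is bounded uniformly in $\varepsilon$.

So $\mathbb P(J>0)\ge c$ for all small $\varepsilon$. The set $\bigcup\{\mathcal V_t:1\le L_t^*\le4\}$ is compact, by joint continuity of local times. With probability at least $c$ it comes within distance $\varepsilon$ of $K$. Letting $\varepsilon\to0$ shows that it meets $K$ with probability at least $c$. ∎

## References

1. M. T. Barlow, Necessary and sufficient conditions for the continuity of local time of Lévy processes, *Ann. Probab.* 16 (1988), 1389–1427.
2. R. F. Bass, The rate of escape of the most visited site of Brownian motion, *Electron. J. Probab.* 28 (2023), no. 20.
3. R. F. Bass, N. Eisenbaum and Z. Shi, The most visited sites of symmetric stable processes, *Probab. Theory Related Fields* 116 (2000), 391–404.
4. R. F. Bass and P. S. Griffin, The most visited site of Brownian motion and simple random walk, *Z. Wahrsch. Verw. Gebiete* 70 (1985), 417–436.
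5. J. Bertoin, *Lévy Processes*, Cambridge University Press, 1996.
6. N. Eisenbaum and D. Khoshnevisan, On the most visited sites of symmetric Markov processes, *Stochastic Process. Appl.* 101 (2002), 241–256.
7. P. Erdős and P. Révész, On the favourite points of a random walk, in *Mathematical Structures, Computational Mathematics, Mathematical Modelling* 2 (1984), 152–157.
8. C. Hao, X. Li, I. Okada and Y. Zheng, Favorite sites for simple random walk in two and more dimensions, arXiv:2409.00995.
9. Y. Le Jan, *Markov Paths, Loops and Fields*, Lecture Notes in Math. 2026, Springer, 2011.
10. B. Li, Y. Xiao and X. Yang, On the favorite points of symmetric Lévy processes, arXiv:1711.04210.
11. M. A. Lifshits and Z. Shi, The escape rate of favorite sites of simple random walk and Brownian motion, *Ann. Probab.* 32 (2004), 129–152.
12. M. B. Marcus, The most visited sites of certain Lévy processes, *J. Theoret. Probab.* 14 (2001), 867–885.
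13. M. B. Marcus and J. Rosen, *Markov Processes, Gaussian Processes, and Local Times*, Cambridge University Press, 2006.
14. G. M. Molchan, Maximum of a fractional Brownian motion: probabilities of small values, *Comm. Math. Phys.* 205 (1999), 97–111.
15. Z. Shi and B. Tóth, Favourite sites of simple random walk, *Period. Math. Hungar.* 41 (2000), 237–249; arXiv:math/0006173.
16. F. Spitzer, *Principles of Random Walk*, 2nd ed., Springer, 1976.
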